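\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{assump}{Assumption}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\bb}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Huygens' principle for FitzHugh--Nagumo systems\\ with periodic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
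We study FitzHugh--Nagumo systems in $\rr^N$ with a periodic diffusion matrix, rapidly oscillating coupling coefficients, and a small but fixed recovery rate. We assume that the scalar Nagumo equation in the same medium shows neither blocking nor stable periodic patterns. This holds in every medium if the excitation threshold is small. We prove that pulsating pulses exist in all directions, that every point fires exactly once after a stimulus of arbitrary shape, and that on large scales the activation time converges to the viscosity solution of the eikonal equation formed with the exact pulse speeds. The convergence persists through collisions and corners, although the system has no comparison principle.
\end{abstract}

\section{Introduction}

The FitzHugh--Nagumo equations \cite{Fi,NAY} are the basic model of excitable media such as nerve and heart tissue. A strong stimulus lifts the voltage $u$ to an excited level. The inhibitor $v$ then builds up slowly, forces $u$ back to rest, and decays. On the line and for constant coefficients, this cycle travels as a stable pulse \cite{Ca,Ha,Jo,Ya}. We place the system in a periodic medium of any dimension,
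\begin{equation}\label{eq:orig}
\begin{aligned}
u_t&=\operatorname{div}(A(x)\nabla u)+f(u)-\alpha(\tfrac x\eps)v,\\
v_t&=\delta\big(\beta(\tfrac x\eps)u-\gamma v\big),
\end{aligned}\qquad x\in\rr^N,
\end{equation}
where $f(u)=u(1-u)(u-a)$ and $A,\alpha,\beta$ are $\zz^N$-periodic. The matrix $A$ need not be nearly constant or rapidly oscillating. The numbers $\delta$ and $\eps$ are small and independent of each other.

We ask how an excitation spreads over long times. In electrophysiology the accepted answer is Huygens' principle: the time $\cT(x)$ at which $x$ is activated should solve the eikonal equation
\begin{equation}\label{eq:eik}
H(\nabla\cT)=1,\qquad H(q):=|q|\,c(q/|q|),
\end{equation}
where $c(e)$ is the pulse speed in direction $e$. Such laws have been derived by formal asymptotics \cite{Ke,CGR}. A proof has to construct the pulses, exclude that the wave breaks up or re-enters, and follow it through collisions.

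Gurevich and Reichelt \cite{GR} studied \eqref{eq:orig} for $N=1$ and $A=1$, also with inhibitor diffusion. They found pulses of the two-scale limit $\eps\to0$ and proved that these approximate solutions on bounded time intervals. Related results on waves of systems concern rapid oscillations \cite{MSU,BM}, periodic lattices \cite{SH}, planar pulses \cite{TN}, and slowly varying cylinders \cite{TBS}. Interface laws for systems of FitzHugh--Nagumo type were justified in \cite{Ch,SS}, see also \cite{GGI}. There the medium is homogeneous and the ratio of the two time scales tends to zero. For scalar equations the theory is much more complete. We refer to \cite{Xi,BH1,DHZ,Du,GiR} for pulsating fronts, to \cite{GF,Ro} for spreading shapes, and to \cite{BS} for motion past singularities. The results on shapes and singularities depend on the comparison principle. To our knowledge, neither pulses in all directions nor \eqref{eq:eik} have been established for an excitable system in a periodic medium.

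We prove both, under a hypothesis on the scalar equation only (Assumption \ref{as:scalar}). For constant $A$ it holds for all $a\in(0,\frac12)$, and for arbitrary $A$ it holds for small $a$. The parameters $\delta$ and $\eps$ stay \emph{fixed} while the spatial scale tends to infinity, so \eqref{eq:eik} contains the true pulse speeds. We use neither convexity nor smoothness of $H$. For a bounded stimulus, the excited region is asymptotically the boundary of the Wulff shape
\[
\mathcal W=\{x:\ x\cdot e\le c(e)\text{ for all }|e|=1\}.
\]

The main step replaces the touching argument for viscosity solutions \cite{Ev}. Near the front, \eqref{eq:orig} is a small nonlocal perturbation of a scalar equation. At a touching point the perturbation may still dominate, because the solution can be much flatter there than a short distance away. We therefore average over all lattice translates of the solution, with a weight that is exponential in the distance to the test function. The averaged deviation from the pulse has a sign, is of the size of a variance, and grows only polynomially. The perturbation then becomes negligible, and Harnack's inequality forces the variance to vanish. The weight is suggested by the Cole--Hopf transformation, and the limit measure is built like Patterson's conformal measures \cite{Pa}. For scalar equations we use the sliding method as in \cite{BH2}.

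\emph{Outline.} Section \ref{sec:scalar} contains the assumptions and the facts on scalar fronts. In Section \ref{sec:pulses} we construct the pulses, describe the response to a stimulus, and show that a pulse is controlled by its front. The main result, Theorem \ref{thm:main}, is proved in Section \ref{sec:eik}. Three auxiliary lemmas are in the appendix.

\section{Assumptions and fronts of the scalar equation}\label{sec:scalar}

\begin{assump}\label{as:coeff}
The matrix $A$ is smooth, periodic, symmetric and positive definite. The functions $\alpha,\beta$ are bounded and periodic, with $\inf\alpha\beta>0$ and $\int_{[0,1]^N}\alpha\beta=1$. Moreover, $0<a<\frac12$, $0<\gamma\le1$, and $1/\eps\in\mathbb N$.
\end{assump}

If $v$ vanishes initially, or the solution is entire and bounded, we may divide $v$ by $\beta(x/\eps)$. With $\cA:=\operatorname{div}(A\nabla\,\cdot)$ and $\kappa(x):=(\alpha\beta)(x/\eps)$ we obtain
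\begin{equation}\label{eq:sys}
u_t=\cA u+f(u)-\kappa v,\qquad v_t=\delta(u-\gamma v).
\end{equation}
Freezing $v$ at a constant $m$ and averaging $\kappa$ gives
\begin{equation}\tag{N$_m$}
u_t=\cA u+f(u)-m .
\end{equation}

Let $u_\flat<u_\sharp$ be the critical points of $f$ and $m_\sharp:=f(u_\sharp)$. Then $u_\sharp\ge\frac23$ and $m_\sharp\le\frac4{27}$. For $f(u_\flat)\le m\le m_\sharp$, let $h_-(m)\le h_0(m)\le h_+(m)$ be the roots of $f=m$. Put $h^*:=\frac23(1+a)\in(u_\sharp,1)$ and $m_*:=f(h^*)$. Since $f(h^*-u)=m_*-f(u)$, the \emph{reflection} $u\mapsto h^*-u$ turns (N$_m$) into (N$_{m_*-m}$). The slow flow $\bar v(\sigma)$ is defined by
\[
\bar v'=h_+(\bar v)-\gamma\bar v,\qquad\bar v(0)=0,
\]
and $\sigma_*$ by $\bar v(\sigma_*)=m_*$. We write $\bb_r$ for balls, $\la x\ra:=1+|x|$, and $\lambda_2>0$ for the spectral gap of $-\cA$ on the torus.

\begin{assump}\label{as:scalar}
\begin{enumerate}
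\item For $m\le0$, every nonconstant $\zz^N$-periodic steady state of \textup{(N$_m$)} is linearly unstable.
\item There are $u_*\in(a,1)$ and $R>0$ such that the solution of \textup{(N$_0$)} with initial value $u_*\one_{\bb_R}$ tends to $1$ locally uniformly.
\end{enumerate}
\end{assump}

\begin{lemma}
Assumption \ref{as:scalar} holds if $A$ is constant. For arbitrary $A$ it holds if $a<a_0(A)$, where $a_0(A)>0$.
\end{lemma}
\begin{proof}
For constant $A$, the derivatives of a steady state are sign-changing zero modes. This gives the first part, and the second is in \cite{AW}.

Let $A$ be arbitrary and $a\to0$. Nonconstant steady states require $m>f(u_\flat)$. Those with $m\le0$ therefore converge to a periodic solution $0\le q\le1$ of $\cA q+q^2(1-q)=0$. Integration gives $q\equiv0$ or $q\equiv1$. Near these values $f'\le\lambda_2/2$, so the steady states are constant by Poincar\'e's inequality.

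Now take $a=0$ and the initial value $\frac35\one_{\bb_r}$. Since $f\ge0$, the Gaussian lower bound \cite{Ar} gives $u(r^2,\cdot)\ge c$ on $\bb_{3r}$, with $c$ independent of $r$. For large $r$, comparison with the ODE yields $u>\frac35$ on $\overline{\bb}_{2r}$ at a later time. This persists for small $a$. Iteration over lattice translates and another ODE comparison give the second part.
\end{proof}

Both assumptions are in force from now on. We fix $u^*\in[u_*,1)$. A \emph{stimulus} is an initial condition with
\[
u_*\one_{K+\bb_R}\le u(0,\cdot)\le u^*\one_{K+\bb_{2R}},\qquad v(0,\cdot)=0,
\]
where $K\subset\zz^N$ is any nonempty set. We also fix $m^\dagger=\bar v(\sigma^\dagger)\in(m_*,m_\sharp)$, and then $\theta\le\frac1{100}$ so small that
\[
4\theta<u_\flat,\qquad h_+(m^\dagger)>u_\sharp+6\theta,\qquad h_0(m^\dagger)<u_\sharp-2\theta,
\]
and $f'\le\lambda_2/2$ on $[u_\sharp-2\theta,\infty)$. On $I_-:=(-\infty,4\theta]$ and $I_+:=[u_\sharp+\theta,\infty)$ we have $f'\le-c_0<0$.

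A point is \emph{damped} for two solutions if both values lie in $I_-$ or both lie in $I_+$. Their difference solves $w_t=\cA w+c\,w+\text{forcing}$, with $c\le-c_0$ at damped points. Hence
\begin{equation}\label{eq:damp}
(\partial_t-\cA+c_0)w_\pm\le Cw_\pm\one_{\rm undamped}+(\text{forcing})_\pm .
\end{equation}
By the Gaussian upper bound, $w_\pm$ is at most an exponentially weighted integral of the right-hand side over the past. When we apply Lemma \ref{lem:lin} to a difference, we move $(c+c_0)_+w$ into the term $G$.

The symbol $o(1)$ refers to $\delta,\eps\to0$, and constants do not depend on $\delta$ or $\eps$. Invariant rectangles bound all solutions by a fixed constant. Away from the initial time, $\nabla u$, $u_t$ and $u_{tt}$ are bounded as well. Since $\kappa\rightharpoonup1$, translates of solutions in time and by lattice vectors have subsequential limits as $\delta,\eps\to0$. In such a \emph{local limit}, $v$ does not depend on $t$ and $u_t=\cA u+f(u)-v$.

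\begin{lemma}\label{lem:inv}
There are $m_0,c_1,r_1,r_2>0$ with the following property. If $u\ge h_-(m_0)$ is a bounded supersolution of \textup{(N$_{m_0}$)} and $u(0,\cdot)\ge\frac35$ on $\bb_{r_1}(x_0)$, then $u(t,x)\ge1-\theta/2$ for $|x-x_0|\le c_1t-r_2$.
\end{lemma}
\begin{proof}
For large $r$, the solution of (N$_0$) starting from $\frac35\one_{\bb_r}$ tends to $1$ locally uniformly. At some time it exceeds $\frac35$ on $\overline\bb_{r+1}$. This persists for small $m_0$ and the background value $h_-(m_0)$. Iterate over lattice translates and compare with the ODE.
\end{proof}

We take $m_0$ so small that the first part of Assumption \ref{as:scalar} holds for $m\le m_0$. This is possible because a limit of steady states that are not unstable must be $h_\pm(0)$, and steady states near these values are constant. We put $m_1:=m_*-m_0=\bar v(\sigma_1)$. By reflection, for $m\ge m_1$ the lower state invades and nonconstant periodic steady states are unstable.

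\begin{defin}
A bounded solution of \textup{(N$_0$)} on $\{t<t_0\}$, $t_0\le\infty$, has \emph{finite width} if there are $L$ and $T:\rr^N\to(-\infty,\infty]$ such that $u(t,x)\le2\theta$ for $t<T(x)$, and $u(t,y)\ge1-\theta$ for $t>T(x)+L$ and $|y-x|\le1$. For $t_0=\infty$ we require $T$ to be finite. We use the same term when a Lipschitz forcing $F$ is added to the equation.
\end{defin}

\begin{lemma}\label{lem:front}
(i) There is $L_0$ such that every solution of \textup{(N$_0$)} that has finite width or starts from a stimulus satisfies
\[
u(t,x)\ge\theta,\ \ t'\ge t+L_0,\ \ |y-x|\le1\quad\Longrightarrow\quad u(t',y)\ge1-\theta/2 .
\]

(ii) Entire solutions of finite width satisfy $u_t>0$.

(iii) For each unit vector $e$ there is a solution $\varphi_e(t-e\cdot x/\bar c(e),x)$ of finite width, with $\bar c(e)>0$ and $\varphi_e$ periodic in its second argument. Normalized by $\max\varphi_e(0,\cdot)=\theta$, it is unique and depends continuously on $e$. We put $\bar H(q):=|q|\bar c(q/|q|)$.

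(iv) Let $u$ be entire and of finite width, with forcing $F$. If $F\le0$ and $T(x)\ge q\cdot x-C$, then $\bar H(q)\ge1$. If $F\ge0$ and $T(x)\le q\cdot x+C$, then $\bar H(q)\le1$. Both conclusions are strict if $\inf|F|>0$.
\end{lemma}
\begin{proof}
\emph{Step 1: monotonicity.} For a fixed large $M>1/c_1$ we claim that
\begin{equation}\label{eq:cone}
u(t,x)\ge u(t-M,x+j)\qquad\text{for } j\in\zz^N,\ |j|\le1 .
\end{equation}
For a stimulus this follows by comparison, since $u(M,\cdot)>u^*$ on $K+\bb_{2R+1}$. For finite width we apply Lemma \ref{lem:slide}. If the claim fails, some limit of finite width satisfies $u(t,x)=u(t-\tau,x+j)$ with $\tau>M$ and has $u(0,x_0)\in[3\theta,1-3\theta]$. It takes the same value at $(-n\tau,x_0+nj)$, so a bounded time later it exceeds $1-\theta$ on a ball of radius $r_1$ there. For large $n$, Lemma \ref{lem:inv} gives $u(0,x_0)\ge1-\theta/2$, a contradiction.

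Sliding $u$ against its own time translates proves $u_t\ge0$ for entire solutions, since a solution of finite width cannot be periodic in time. The strong maximum principle gives (ii).

\emph{Step 2: uniform width.} Let $\theta'>0$ and $w(t,x):=u(t,x)-u(t-M,x)$. We claim that $w\ge\eta(\theta')>0$ wherever $\theta\le u\le1-\theta'$. For a stimulus, $w(M,\cdot)$ is bounded below on every fixed neighborhood of $K$, which proves the claim on bounded time intervals. If the claim fails, Lemma \ref{lem:linger} shows that $u$ stays arbitrarily close to an unstable steady state, on a ball, at all earlier times. For finite width this contradicts $u\to0$ as $t\to-\infty$. For a stimulus it contradicts the lower bound on $w$ at time $2M$.

So $u(t,x)\ge\theta$ implies $u(t+nM,x)\ge1-\theta'$ with bounded $n$. For small $\theta'$, Harnack's inequality for $1-u$ gives $u\ge\frac35$ on $\bb_{r_1}(x)$ one time unit earlier. Lemma \ref{lem:inv} proves (i).

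\emph{Step 3: existence of fronts.} The initial value $u_*\one_{K+\bb_R}$ with $K=\{j:j\cdot e\le0\}$ gives $u(t,x+j)\le u(t,x)$ for $j\cdot e\ge0$. By (i), some limit of translates is an entire solution of finite width with this property. Apply Lemma \ref{lem:slide} to $u(t+\tau,x+e_i)$ and $u$, successively for the basis vectors $e_i$. Passing to the limit each time, we obtain a solution with $u(t+p\cdot j,x+j)=u(t,x)$. By (ii), $p\cdot j\ge0$ whenever $e\cdot j\ge0$, so $p$ is a nonnegative multiple of $e$. Finally $p\ne0$, because a solution that is at most $2\theta$ on a whole time slice decays.

\emph{Step 4: speeds.} Let $F\le0$, $T\ge q\cdot x-C$ and $\bar H(q)<1$. As above $q\neq0$. On $\{t<0\}$ we slide the front with direction $q/|q|$ over $u$. The gap between the two transition zones tends to infinity as $t\to-\infty$, so Lemma \ref{lem:slide} applies and a touching limit is impossible. Thus $u$ lies below all translates of the front, that is, $u\le0$, a contradiction. The second case is symmetric. If $\inf|F|>0$, touching is impossible also for $\bar H(q)=1$. This proves (iv) and the uniqueness of the speed. Uniqueness of the profile follows by sliding, and continuity follows from uniqueness and (i).
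\end{proof}

\section{Pulses in the periodic system}\label{sec:pulses}

In the next definition, $L$ is a constant, chosen large enough for Theorems \ref{thm:exist} and \ref{thm:stim}. We call $t-T(x)$ the \emph{age} of the point $(t,x)$.

\begin{defin}\label{def:pulse}
A bounded entire solution of \eqref{eq:sys} is a \emph{single pulse} if there are $T,B:\rr^N\to\rr$ with the following properties.
\begin{enumerate}
\item[(P1)] $|T(x)-T(y)|+|B(x)-B(y)|\le L\la x-y\ra$ and $\sigma_1\le\delta(B-T)\le\frac3{10}$.
\item[(P2)] $u\le2\theta$ for $t\notin(T,B+L)$. For $T+L\le t\le B-L$ we have $u\ge u_\sharp-2\theta$ and $u-\gamma v\ge\frac13$, and also $u\ge u_\sharp+4\theta$ if the age is at most $\sigma^\dagger/\delta$.
\end{enumerate}
It is \emph{pulsating with slope $p$} if it is invariant under $(t,x)\mapsto(t+p\cdot j,x+j)$ for all $j\in\zz^N$. In Proposition \ref{prop:control} we also allow a forcing $|F|\le\delta$ in the first equation.
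\end{defin}

Lemma \ref{lem:lin} gives, for single pulses,
\begin{equation}\label{eq:edge}
|v|\le C\delta\big(1+(t-T)_+\big),\qquad\text{and}\quad|u|\le Ce^{-c(T-t)}\ \text{ if }F=0 .
\end{equation}
Their local limits near $T$ are thus entire solutions of (N$_0$) of uniformly bounded width. Let $F=0$ and let $\delta,\eps$ be small. By Lemma \ref{lem:front}(ii), $u(\cdot,x)$ rises through any fixed compact set of levels in $(0,1)$ with $u_t\ge c>0$, within a bounded time of $T(x)$. It stays above these levels at least until age $\delta^{-2/3}$.

\subsection{Existence of pulsating pulses}

\begin{theorem}\label{thm:exist}
For all small $\delta,\eps$ and every unit vector $e$, system \eqref{eq:sys} has a pulsating single pulse $(U,V)$ with slope $p=e/c(e)$, where $c(e)=\bar c(e)+o(1)$. With $s:=t-p\cdot x$, one can take $T=p\cdot x$ and $B=p\cdot x+\ell$, where $\delta\ell=\sigma_*+o(1)$. Moreover,
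\[
U=\varphi_e(s,x)+o(1)\ \text{ for }s\le\delta^{-2/3},\qquad U=h^*-\varphi_e(s-\ell,x)+o(1)\ \text{ for }|s-\ell|\le\delta^{-2/3},
\]
and the same holds for the time derivatives. All estimates are uniform in $e$.
\end{theorem}
\begin{proof}
\emph{Step 1: approximate solution.} Let $\lambda$ be near $1$ and $\sigma$ near $\sigma_*$. Put $d:=|\lambda-1|+|\sigma-\sigma_*|$, $p:=\lambda e/\bar c(e)$ and $\ell:=\sigma/\delta$. We work with bounded functions of $(s,x)$ that are periodic in $x$. Then $V=\mathcal KU:=\delta\int_0^\infty e^{-\delta\gamma r}U(t-r,x)\,dr$.

Let $V^0(s):=\bar v(\delta s_+)$ for $s\le\ell$, continued by $(V^0)'=\delta(h_-(V^0)-\gamma V^0)$. Let $h(s)$ be a mollification, on the unit scale, of the function that equals $h_+(V^0)-1$ for $s<\ell$ and $h_-(V^0)$ for $s>\ell$. Its jump is $O(d)$, since $h_-(m_*)=h^*-1$. The bounded solution of $(\partial_t-\cA+1)W_1=(1-\kappa)V^0$ is $o(1)$, because all its local limits vanish. Set
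\[
U^0:=\varphi_e(s,x)-\varphi_e(s-\ell,x)+h(s)+W_1 .
\]
Then $\mathcal KU^0=V^0+o(1)$. The residual of $U^0$ is $o(1)$, plus a term $O(d)$ supported within distance $\delta^{-1/2}$ of $s=0$ and $s=\ell$.

\emph{Step 2: a modified problem.} Fix a smooth bump function $\chi\ge0$. We seek $U=U^0+W$ and numbers $\mu_1,\mu_2$ with
\begin{equation}\label{eq:mod}
U_t-\cA U-f(U)+\kappa\mathcal KU=\mu_1\chi(s)-\mu_2\chi(s-\ell),\qquad W(0,0)=W(\ell,0)=0 .
\end{equation}
We claim that the linearization at $U^0$ has a uniformly bounded inverse in the supremum norm for small $d,\delta,\eps$. With $\min\{f'(U^0),-c_0\}$ in place of $f'(U^0)$, the differential operator is invertible by Lemma \ref{lem:lin}. The two coefficients differ only near $s=0$ and $s=\ell$, so the problem is Fredholm of index zero. It suffices to prove the a priori estimate.

Suppose that $\|W\|_\infty+|\mu_1|+|\mu_2|=1$ while the data and $d,\delta,\eps$ tend to zero. By \eqref{eq:R2}, $\mathcal KW\to0$. Near either layer, $W$ converges to a bounded pulsating solution of
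\[
w_t-\cA w-f'(\varphi_e)w=\mu\chi,\qquad w(0,0)=0 .
\]
We may assume $\mu\ge0$. Let $\tau$ be the least number with $w+\tau\partial_s\varphi_e\ge0$ on a wide strip $\{|s|\le C\}$. Then this function is nonnegative everywhere and vanishes somewhere. By the strong maximum principle and periodicity it vanishes identically. Hence $\mu=0$ and $w=0$. Now \eqref{eq:R1} gives $\|W\|_\infty\to0$, a contradiction.

By contraction, \eqref{eq:mod} has a locally unique solution, of size $O(d)+o(1)$. By uniqueness and compactness, $\mu_1$ and $\mu_2$ are continuous in $(\lambda,\sigma)$. Moreover, \eqref{eq:R2} gives $V=V^0+o(1)$.

\emph{Step 3: removal of the multipliers.} As $\delta,\eps\to0$, the function $U$ near $s=0$ and the function $h^*-U$ near $s=\ell$ converge to solutions of (N$_0$) of finite width and slope $p$. Their forcings are
\[
\mu_1\chi\qquad\text{and}\qquad\bar v(\sigma)-m_*+\mu_2\chi .
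\]
By Lemma \ref{lem:front}(iv), $\pm\mu_1<0$ in the limit if $\lambda=1\pm d_1$. Likewise $\pm\mu_2<0$ if $\sigma=\sigma_*\pm d_2$ and $\lambda=1$. By compactness the latter remains true for $|\lambda-1|\le d_1$, if $d_1\ll d_2$. The Poincar\'e--Miranda theorem gives a zero of $(\mu_1,\mu_2)$ in this rectangle for small $\delta,\eps$.

As $d_2$ is arbitrary, we can arrange $d=o(1)$. Then $U=U^0+o(1)$, which implies (P1) and (P2) with strict margins. The statement on $U_t$ follows by interpolation. Uniformity in $e$ holds because the family $\{\varphi_e\}$ is compact.
\end{proof}

\subsection{Response to a stimulus}

\begin{theorem}\label{thm:stim}
Let $\delta,\eps$ be small. For every stimulus, the solution of \eqref{eq:sys} satisfies \textup{(P1)} and \textup{(P2)} for $t>0$, where $T(x):=\inf\{t>0:u(t,x)\ge\theta\}$. Moreover, $u\le\theta$ for $t\ge B+L$, and
\[
|u|+|v|\le Ce^{-c\delta(t-B(x))},\qquad c\dist(x,K)-C\le T(x)\le C(1+\dist(x,K)).
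\]
\end{theorem}
\begin{proof}
Let $L_1:=L_0+1$ and $B(x):=\inf\{t\ge T(x)+L_1:u(t,x)\le u_\sharp-\theta\}$. Choose $\sigma_0<\sigma_1/4$ such that $h_+(\bar v)-\bar v\ge1-\theta$ on $[0,2\sigma_0]$. Constants $M'>1/c_1$ and then $L_2$ are chosen below. Consider the following properties, for all $x$, all $|y-x|\le1$, and all lattice vectors $|j|\le1$.
\begin{enumerate}
\item[(B1)] If $T(y)+L_1\le t\le T(x)+\sigma_1/\delta$, then $u(t,x)\ge h_+\big(\bar v(\delta(t-T(x))_+)\big)-\theta$.
\item[(B2)] If $t\ge B(y)+L_2$, then $u(t,x)\le\theta$.
\item[(B3)] If $t\ge T(x)+\sigma_0/\delta$ and $u(t,x)\ge2\theta$, then
\[
w_j(t,x):=u(t-M',x+j)-u(t,x)\ge\delta^2 .
\]
\end{enumerate}
Let $[0,t_*)$ be the maximal interval on which they hold. Suppose that $t_*<\infty$ along a sequence $\delta,\eps\to0$. Then one property fails at some point arbitrarily soon after $t_*$. We take local limits around this point and call it $(0,x_0)$.

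\emph{Step 1: consequences for $t<t_*$.} The functions $\min\{T,t_*\}$ and $\min\{B,t_*\}$ change by at most $L_1$ and $L_2$ over unit distances, and $B<t_*$ implies $B\ge T+\sigma_1/\delta$. Lemma \ref{lem:lin} gives the bound for $v$ in \eqref{eq:edge} and the asserted decay after $B$.

Let $D_ju:=u(t,x+j)-u(t,x)$. Its undamped points lie within a bounded time of $T$, or between age $\sigma_1/\delta-C$ and time $B+C$. On the latter interval, except for a bounded part, (B3) gives
\[
|D_ju|\le u(t-M',x)-u(t+M',x).
\]
So the time integral of $|D_ju|$ over undamped points is bounded, and \eqref{eq:R2} gives $|D_jv|\le C\delta$. For ages up to $2\sigma_0/\delta$, the second interval contributes an exponentially small amount. There
\begin{equation}\label{eq:Dv}
|D_jv|\le C_0\delta,\qquad\text{with $C_0$ independent of $M'$ and $L_2$.}
\end{equation}

Next we show that $v$ is constant in all local limits at ages $O(1/\delta)$. It is periodic by the above. By \eqref{eq:damp}, the integral of $|D_ju|$ over such ages is $o(1/\delta)$. Hence, outside a set of times of measure $o(1/\delta)$, every local limit $u$ is periodic and lies either below $\theta$ or above $u_\sharp-\theta$. In both ranges $f'\le\lambda_2/2$. By Poincar\'e's inequality, the $L^2$-oscillation of $u$ over a cell is at most $C$ times that of $v$. Gr\"onwall's lemma in the equation for $v$ shows that the oscillation of $v$ stays $o(1)$.

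An ancient solution of (N$_m$) with $u\ge u_\sharp-\theta$ exists only if $m\le m_\sharp$, and it equals $h_+(m)$ if $m\le m^\dagger$. Therefore, between $T+L_1$ and $B$,
\begin{equation}\label{eq:plateau}
v\le m_\sharp+o(1),\qquad v_t\ge\delta/2,\qquad\delta(t-T)\le\tfrac8{27}+o(1)<\tfrac3{10}.
\end{equation}
Up to age $\sigma^\dagger/\delta$ we have $v=\bar v(\delta(t-T))+o(1)$, and $u$ approaches $h_+(v)$ away from $T$ and $B$. In particular, $v\ge m_1-o(1)$ at time $B$.

Long after $B$ and for ages $O(1/\delta)$, we similarly have $u=h_-(v)+o(1)$. The equation for $v$ then keeps $v\ge-o(1)$, so $u\le o(1)$. For larger ages, the decay estimate gives $|u|\le\theta/2$. Thus (B2) can fail only within a bounded time of $B$.

\emph{Step 2: (B1) does not fail.} If the age at the failure is bounded, the local limit solves (N$_0$) and has finite width or starts from a stimulus. This contradicts Lemma \ref{lem:front}(i). If $T(y)\to0$, then $y$ is within $2R+1$ of $K$, and we use the second part of Assumption \ref{as:scalar} instead, enlarging $L_0$.

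Otherwise the limit solves (N$_m$) with $0\le m\le m_1$. Translate $T$ so that $T(x_0)=0$. By (B1), the limit satisfies $u\ge h_+(m)-\theta$ for $t<\min\{0,T(x)-C\}$. If the failure points have bounded activation times, then $T$ is bounded below and $u\equiv h_+(m)$. If not, the front at the same place converges to an entire solution $u_1$ of (N$_0$) of finite width, with this function $T$. The reflection $h^*-u$ solves (N$_0$) with the negative forcing $m-m_*$. By Lemma \ref{lem:slide} it lies below all time translates of $u_1$. So $u\ge h^*$, and again $u\equiv h_+(m)$. This contradicts the failure of (B1).

\emph{Step 3: (B3) does not fail.} With $z:=v(t,x)-v(t-M',x+j)$ we have
\[
\partial_tw_j=\cA w_j+c\,w_j+\kappa z,\qquad z_t=-\delta(w_j+\gamma z).
\]
Let $M'\ge C_0/\theta$. By \eqref{eq:Dv}, $z\ge\delta M'(1-3\theta)$ for ages between $\sigma_0/(4\delta)$ and $2\sigma_0/\delta$. These points are damped, so $w_j\ge c\delta$ for ages between $\sigma_0/(2\delta)$ and $3\sigma_0/(2\delta)$. The failure therefore occurs at a larger age.

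In the local limit $w_j\ge0$ for $t\le0$. Where $u>2\theta$ this is (B3), and elsewhere it follows from \eqref{eq:damp}. For the failing $j$ we have $w_j(0,x_0)=0$, hence $w_j\equiv0$.

Suppose that the limit takes a value below $u_\sharp-\theta$ at $(t,x)$. Then $m\ge m_1$, and the same value is taken at $(t-nM',x+nj)$. By (B2), a bounded time later $u\le\theta$ on a ball of radius $r_1$ there. For large $n$ the reflected Lemma \ref{lem:inv} gives $u(0,x_0)<\theta$, a contradiction.

So the limit is at least $u_\sharp-\theta$. By (B2), before passing to the limit we have $u\ge u_\sharp-\theta-o(1)$ near the failure point at all ages between $L_1$ and the present one. Two applications of (B3) give
\[
0\le w_j(t,x)\le u(t-2M',x)-u(t,x).
\]
Integrating from age $5\sigma_0/(4\delta)$, we find $\int w_j\,dt\le2M'(\frac13+\theta+o(1))$. With \eqref{eq:plateau},
\[
z\ge\delta M'\big(e^{-3/10}(1-3\theta)-\tfrac23-3\theta\big)\ge c\delta
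\]
on a unit cylinder ending at time $t_*$. As $w_j\ge0$ there, we get $w_j\ge c'\delta$ at the top of the cylinder. This contradicts the failure.

\emph{Step 4: (B2) does not fail.} Let $\theta'>0$. We claim that there is $\eta>0$, independent of $L_2$, such that for small $\delta,\eps$
\begin{equation}\label{eq:drop}
w_0\ge\eta\quad\text{if}\quad B\le t\le B+L_2,\quad t<t_*,\quad h_-(v)+\theta'\le u\le u_\sharp-\theta/2 .
\end{equation}
Otherwise a diagonal sequence with $\delta L_2\to0$ satisfies the hypotheses of Lemma \ref{lem:linger} and converges to an unstable steady state $q$. Note that $w_0\ge-C\delta$ by (B3) and \eqref{eq:damp}, and that the forcing of $w_0$ is $O(\delta)$.

If $\min q<u_\sharp-2\theta$, the lemma shows that $u$ was near $q$ already a time $CL_2$ earlier. Then (B2) gives $q\le\theta$, so $q=h_-(m)$, which is impossible. If $\min q\ge u_\sharp-2\theta$, then $w_0\ge0$ and $v_t>0$ as long as $u$ is near $q$. The lemma now applies without error terms, back to age $2\sigma_0/\delta$. There $u>u_\sharp$, a contradiction. This proves \eqref{eq:drop}.

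Consider the local limit at a failure of (B2). As in Step 3, all $w_j$ are nonnegative. By \eqref{eq:drop}, $u(B(y)+nM',y)\le h_-(m)+\theta'$ for some $n\le C/\eta$. For small $\theta'$, Harnack's inequality for $u-h_-(m)$ gives $h^*-u\ge\frac35$ on $\bb_{r_1}(y)$ one time unit earlier. By Lemma \ref{lem:inv}, $u\le\theta/2$ on $\overline\bb_1(y)$ from time $B(y)+L_2'$ on, with $L_2'$ independent of $L_2$. We choose $L_2>L_2'$ and obtain a contradiction.

Hence $t_*=\infty$, and Step 1 gives the assertions. The lower bound for $T$ follows from the linear estimate $|u|+|v|\le Ce^{Ct-\dist(x,K)}$.
\end{proof}

\subsection{Control of a pulse by its front}

Let $(U,V)$ be the pulse from Theorem \ref{thm:exist}, $s=t-p\cdot x$, and $B_U:=p\cdot x+\ell$. Its \emph{front zone} is $\cZ:=\{|s|\le20L\}$. For a weight $\omega$ and a small fixed radius $r_0$ we set
\[
[W]_\omega:=\sup\big\{\inf\nolimits_{\bb}\omega|W|:\ \bb\subset\cZ\text{ a space-time ball of radius }r_0\big\}.
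\]
With a large fixed $\Lambda$ we also set $\|W\|_\nu:=\sup e^{-\nu(|x|+t/\Lambda)}|W|$.

\begin{prop}\label{prop:control}
Let $(u,v)$ be a single pulse with forcing $|F|\le\delta$ and $|T(0)|\le C$. Put $W:=u-U$, $Z:=v-V$, and
\[
\mathcal D_r:=[W]_{\la x\ra^{-r}}+\sup\la x\ra^{-r}|F|,\qquad r\ge1 .
\]
For fixed $r$, fixed small $\nu>0$, and small $\delta,\eps$, we have
\begin{equation}\label{eq:S1}
\sup\la x\ra^{-r-1}(|W|+|Z|)\le\delta^{-C}\mathcal D_r .
\end{equation}
If $\|W\|_\nu<\infty$, then $\|Z\|_\nu\le C\delta\|W\|_\nu$ and
\begin{equation}\label{eq:S2}
\|W\|_\nu\le C[W]_{e^{-\nu|x|/2}}+C\|F\|_\nu+e^{-c/\sqrt\delta}\mathcal D_r .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: undamped points.} Let $D(x):=T(x)-p\cdot x$. If $|D(x)|\ge10L$, then (P2) gives $|W|\ge\frac12$ at $s=-L$ or at $s=2L$. Hence $|W|\ge\frac14$ on a ball of radius $r_0$ in $\cZ$ near $x$. Put
\[
\rho(x):=\sup_{|s|\le11L}|W|+|D(x)|\one_{|D(x)|\ge10L}.
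\]
The back of $U$ crosses the levels $[2\theta,u_\sharp+4\theta]$ with $U_t\le-c$. At points with $t\ge T+L$ and $u\in J:=[3\theta,u_\sharp+3\theta]$, define $b(t,x)$ by $U(t-b,x)=u(t,x)$, with $t-b$ in the back of $U$. Let $\Theta(x):=\sup_t|b(t,x)|$. Then
\[
|B-B_U|-C\le\Theta\le|D|+C/\delta .
\]

The supremum and the time integral of $|W|$ over the undamped points at $x$ are at most $C(\rho+\Theta)$. This is clear if $\delta|D|$ exceeds a small constant. Otherwise the undamped points lie in the intervals between $T$ and $p\cdot x$ and between $B$ and $B_U$, enlarged by a constant. The first interval contributes $C\rho$. The second contributes $C\Theta$, because for small $\Theta$ every undamped point in it has $u\in J$.

In Steps 1 to 3, let $\|\cdot\|$ be the supremum norm with weight $\omega:=(1+\delta^2|x|)^{-r-1}$. Lemma \ref{lem:lin} gives
\begin{equation}\label{eq:WZ}
\|W\|+\delta^{-1}\|Z\|\le C\big(\|\rho\|+\|\Theta\|+\delta^{-1}\|F\|\big).
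\end{equation}

\emph{Step 2: the back follows the front.} We claim that $\|\Theta\|\le C(\|\rho\|+\delta^{-1}\|F\|)$. Suppose that this fails along a sequence. Choose $(t_0,x_0)$ with $\omega(x_0)|b(t_0,x_0)|\ge(1-\delta^2)\|\Theta\|$. Let $\tau:=b(t_0,x_0)$, $\vs:=\operatorname{sign}\tau$, and $P(x):=(1+\delta^2|x-x_0|)^{r+1}$. Then
\[
\Theta\le(1+2\delta^2)|\tau|P,\qquad\rho+\delta^{-1}|F|=o(|\tau|)P .
\]
It follows that $|\tau|\le C/\delta$ and $D(x_0)=o(1/\delta)$. Also $t_0=B(x_0)+O(1)$. For $\vs=1$ this comes from the maximality of $\tau$, and for $\vs=-1$ from the last part of (P2). Set
\[
w:=\vs\big(U(t-\tau,x)-u\big),\qquad z:=\vs\big(v-V(t-\tau,x)\big).
\]
Then $w(t_0,x_0)=0$, and
\[
w_t=\cA w+c\,w+\kappa z-\vs F,\qquad z_t=-\delta(w+\gamma z).
\]
By \eqref{eq:WZ}, $|w|+\delta^{-1}|z|\le C|\tau|P$.

Consider points within distance $\delta^{-1/2}$ of $(t_0,x_0)$. If $u\in J$, the bound on $\Theta$ gives $w\ge-C\delta^2|\tau|\la x-x_0\ra$. If $u\notin J$ and $w<0$, the point is damped. To see this, apply the bound on $\Theta$ at the times when $u$ crosses the endpoints of $J$. Thus \eqref{eq:damp} bounds $w_-$, on bounded neighborhoods of $(t_0,x_0)$, by an exponentially weighted integral of $z_-$ plus $o(\delta|\tau|)$. In particular $w\ge-C\delta|\tau|$ there.

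We show that $z\ge\delta|\tau|/4$ on every fixed cylinder in the past of $(t_0,x_0)$. Along a subsequence one of two cases occurs.

First let $|\tau|\to\infty$, and put $t_1:=\min\{B(x_0),B_U(x_0)\}$. At the position $y$, the second interval of Step 1 begins after $t_1-C\la y-x_0\ra$. So \eqref{eq:R2} gives $Z=O(\delta)+o(\delta|\tau|)$ near $(t_1,x_0)$. For $\vs=1$ and $\vs=-1$, respectively, we write
\[
z=v(t)-v(t-\tau)+Z(t-\tau),\qquad z=V(t+|\tau|)-V(t)-Z(t).
\]
In both formulas $Z$ is evaluated near $t_1$, and the increment is at least $\delta(|\tau|/3-C)$ by (P2).

Now let $\tau$ be bounded. The limit of $w/|\tau|$ is a nonnegative solution of a linear equation and vanishes at $(t_0,x_0)$. Hence $w=o(|\tau|)$ locally uniformly in the past. For large $L'$, estimate \eqref{eq:R2} gives $|Z(t_0-L',x)|\le\delta|\tau|(Ce^{-cL'}+o(1))$ for $x$ in the cylinder. With (P2) for $U$, we get $z(t_0-L',x)\ge\frac3{10}\delta|\tau|$. Integrating the equation for $z$ gives the assertion.

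Consequently $w\ge-o(\delta|\tau|)$ on a unit cylinder, where the forcing of $w$ is at least $c\delta|\tau|$. This gives $w(t_0,x_0)>0$, a contradiction.

\emph{Step 3: proof of \eqref{eq:S1}.} We now have $\|W\|+\|Z\|\le C(\|\rho\|+\delta^{-1}\|F\|)$. Since $|D(x)|\le C\la x\ra$, the second term of $\rho$ has norm at most $\delta^{-C}\mathcal D_r$. For the first term, take a point of $\{|s|\le11L\}$ where $\omega|W|$ is almost maximal. By the interior H\"older estimate, $\omega|W|$ varies by at most $Cr_0^{1/2}(\|W\|+\|Z\|+\|F\|)$ on the ball of radius $r_0$ around it. For small $r_0$ this is absorbed, and \eqref{eq:S1} follows.

\emph{Step 4: proof of \eqref{eq:S2}.} The bound for $Z=\mathcal KW$ is immediate. By \eqref{eq:damp}, it remains to estimate the weighted supremum of $|W|$ over undamped points. These satisfy $t\ge-C\la x\ra$, so for large $\Lambda$ their weight is at most $Ce^{-\nu|x|/2-\nu t_+/\Lambda}$. Those with $|x|+|t|\ge\delta^{-1/2}$ contribute $e^{-c/\sqrt\delta}\mathcal D_r$ by \eqref{eq:S1}. The others have $|D(x)|\ge10L$ or $|s|\le11L$, and they are treated as in Step 3.
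\end{proof}

\section{Justification of the eikonal equation}\label{sec:eik}

Let $H$ be defined by \eqref{eq:eik} with the speeds from Theorem \ref{thm:exist}, and $H(0):=0$. We can now state the main result.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{as:coeff} and \ref{as:scalar} hold. There are $\delta_0,\eps_0>0$ such that the following is true for all fixed $\delta<\delta_0$ and $\eps<\eps_0$.

(i) In each direction, the pulsating single pulse is unique up to time shifts. The function $H$ is continuous.

(ii) Let $(u_n,v_n)$ be the solutions generated by stimuli on sets $K_n$, and let $T_n$ be their activation times. Suppose that $\dist(\cdot,K_n/n)\to\dist(\cdot,K)$ for a nonempty closed set $K\subset\rr^N$. Then $T_n(nx)/n\to\cT(x)$ locally uniformly, where $\cT$ is the unique nonnegative Lipschitz viscosity solution of
\[
H(\nabla\cT)=1\ \text{ in }\rr^N\setminus K,\qquad\cT=0\ \text{ on }K .
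\]

(iii) If $\cT$ is differentiable at $x\notin K$, there are $j_n\in\zz^N$ with $j_n/n\to x$, and times $t_n$, such that $(u_n,v_n)(\cdot+t_n,\cdot+j_n)$ converges locally uniformly to the pulse with slope $\nabla\cT(x)$.

(iv) For a bounded stimulus,
\[
T(x)=\max_{|e|=1}\frac{x\cdot e}{c(e)}+o(|x|)\qquad\text{as }|x|\to\infty,
\]
and $t^{-1}\{u(t,\cdot)>\theta\}$ converges to $\partial\mathcal W$ in the Hausdorff distance.
\end{theorem}

The proof rests on a rigidity property. Fix a pulse $U$ with slope $p$. The lattice acts on points $\xi=(t,x)$ by $\xi+j:=(t+p\cdot j,x+j)$, and on solutions by $(S_ju)(\xi):=u(\xi+j)$. For a single pulse $u$ and $\xi\in\cZ$, let $t+g(\xi)$ be the first time at which $u(\cdot,x)$ reaches the level $U(\xi)$. By the remarks after Definition \ref{def:pulse}, $g$ is uniformly Lipschitz in $\xi$ and continuous in $u$. A time shift of $u$ changes $g$ by a constant. Modulo time shifts, the single pulses form a compact set.

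\begin{defin}
Let $k>0$, $\mu\ge0$ and $\vs=\pm1$. A probability measure on single pulses modulo time shifts is a \emph{Gibbs measure} with base point $\xi_0\in\cZ$ if
\begin{equation}\label{eq:gibbs}
\E\big[e^{-\vs k(g(\xi_0+j)-g(\xi_0))}\,\mathcal F(S_ju)\big]=e^{k\mu\,p\cdot j}\,\E\,\mathcal F(u)
\end{equation}
for all $j\in\zz^N$ and all continuous $\mathcal F$.
\end{defin}

\begin{prop}\label{prop:rigid}
There are $k,\mu_0>0$ such that, for small $\delta,\eps$ and all directions, every Gibbs measure with this $k$ and with $\mu\le\mu_0$ has $\mu=0$ and is concentrated on $U$.
\end{prop}
\begin{proof}
We take $\vs=1$. For $\vs=-1$, change the signs of $g$, $W$ and $Z$. Constants are independent of $k$. We first choose $k$ large, and then $\delta,\eps,\mu_0$ small depending on $k$.

\emph{Step 1: choice of the base point.} Multiplying the measure by $e^{-k(g(\xi_1)-g(\xi_0))}$ and normalizing gives a Gibbs measure with base point $\xi_1$. By \eqref{eq:gibbs}, the continuous function
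\[
\xi\mapsto e^{-k\mu t}\,\E\,e^{-k(g(\xi)-g(\xi_0))}
\]
is lattice periodic on $\cZ$. We move the base point to a maximum of this function in a fixed fundamental domain, and call it $\xi_0=(t_0,x_0)$. We normalize each solution by $g(\xi_0)=0$. Then
\begin{equation}\label{eq:sign}
\E\,e^{-kg(\xi)}\le e^{k\mu(t-t_0)}\qquad\text{for }\xi\in\cZ .
\end{equation}
With $\varrho(y):=\min\{y^2,1\}\max\{1,e^{-y}\}$, define
\[
\Gamma_0:=\E\min\{|g|,\tfrac1k\}^2,\qquad\Gamma:=k^{-2}\E\varrho(kg),\qquad\mathcal G:=\Gamma+k^{-2}(1-\E e^{-kg}).
\]
For $t\le t_0$ we have $\mathcal G\ge\Gamma\ge\Gamma_0$. Let $Q_0$ be a bounded fundamental domain of $\cZ$ such that $Q:=\bigcup_{|i|\le1}(Q_0+i)$ lies in $\{t\le t_0-1\}$. Put
\[
X:=\int_Q\mathcal G .
\]
By \eqref{eq:sign}, $\mu\le CkX$. Our aim is to prove $X=0$.

\emph{Step 2: polynomial growth.} We claim that
\begin{gather}
\Gamma_0(\xi_0+j)+\int_{Q_0+j}\Gamma_0\le C\la j\ra^2X\qquad\text{for all }j,\label{eq:ch1}\\
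\int_{Q_0+j}\big(\Gamma+k^{-2}|\E e^{-kg}-1|\big)\le C\la j\ra^2X\qquad\text{if }k\mu|j|\le1 .\label{eq:ch2}
\end{gather}
If $k\mu|j|>1$, then \eqref{eq:ch1} follows from $\Gamma_0\le k^{-2}\le C|j|X$. So let $k\mu|j|\le1$, in which case the factors $e^{k\mu p\cdot j}$ are bounded. For real $y_1,y_2$ we have
\[
\min\{y_1^2,1\}\le C\min\{y_2^2,1\}+Ce^{-y_1}\varrho(y_2-y_1).
\]
Take $y_1=kg(\xi_0+i)$ with $|i|=1$, and $y_2=kg(\xi)$. Then \eqref{eq:gibbs} gives $\Gamma_0(\xi_0+i)\le C\Gamma_0(\xi)+C\Gamma(\xi-i)$. Integration over $Q_0$ yields $\Gamma_0(\xi_0+i)\le CX$.

Join $0$ to $j$ by a shortest lattice path $(j_l)$, and stop when $|g(\xi_0+j_l)|$ first exceeds $1/k$. This shows that
\[
\min\{|g(\xi_0+j)|,\tfrac1k\}\le\sum_l\one_{|g(\xi_0+j_l)|\le1/k}\min\{|g(\xi_0+j_{l+1})-g(\xi_0+j_l)|,\tfrac1k\}.
\]
Each indicator is at most $Ce^{-kg(\xi_0+j_l)}$, so by \eqref{eq:gibbs} each term has second moment at most $CX$. One more step, from $\xi_0+j$ to $\xi+j$, proves \eqref{eq:ch1}. Next, \eqref{eq:gibbs} gives
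\begin{align*}
\E\big[e^{-kg(\xi+j)}\one_{g(\xi+j)\le-1/k}\big]&\le C\,\E\big[e^{-kg(\xi)}\one_{g(\xi)-g(\xi_0-j)\le-1/k}\big]\\
&\le Ck^2\big(\Gamma(\xi)+\Gamma_0(\xi_0-j)\big).
\end{align*}
Together with $\E e^{-kg(\xi+j)}=e^{k\mu p\cdot j}\E e^{-kg(\xi)}$, this proves \eqref{eq:ch2}.

Let $\mathcal E$ be the event that $g\le-k^{-3/4}$ somewhere in $\cZ\cap\{|x|\le k\}$. On $\mathcal E$ we have $g\le-k^{-3/4}/2$ on a set of measure at least $ck^{-N-1}$. By \eqref{eq:ch2}, for large $k$,
\begin{equation}\label{eq:rare}
\mathbb P(\mathcal E)\le k^Ce^{-k^{1/4}/2}X\le X .
\end{equation}

\emph{Step 3: variance and mean of the deviation.} Let $W=u-U$ and $Z=v-V$. By \eqref{eq:edge}, $\|W\|_\nu$ is bounded for small $\nu$. In $\cZ$ we have $|W|\le C\min\{|g|,1\}$. For every $\eta>0$,
\[
\min\{[W]_\omega,\eta\}^2\le C\int_\cZ\min\{\omega|W|,\eta\}^2 .
\]
So \eqref{eq:ch1} gives $\E\mathcal D_r^2\le Ck^2X$ for $r=N+2$. Then \eqref{eq:S2} gives, for each small $\nu$,
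\begin{equation}\label{eq:var}
\E\|W\|_\nu^2\le Ck^2X,\qquad\E\min\{\|W\|_\nu,\tfrac1k\}^2\le C(\log k)^{N+2}X .
\end{equation}
The logarithm comes from the sum $\sum_j\min\{1,k^2e^{-\nu|j|}\}\la j\ra^2$. By \eqref{eq:S1}, also $\E\sup\la x\ra^{-2r-2}(W^2+Z^2)\le\delta^{-C}k^2X$. Interior estimates bound $|W_t|$ by local suprema of $|W|+|Z|$.

Taylor's formula for $u(t+g,x)=U(t,x)$ gives, in $\cZ$,
\begin{equation}\label{eq:taylor}
W=-U_t\,g+O\big(g^2+|g||W_t|\big).
\end{equation}
We use it when $|g|\le1/k$ and obtain for $\bar W:=\E W$
\[
|\bar W|\le C|\E e^{-kg}-1|+Ck^2\Gamma+C\,\E W_t^2\qquad\text{in }\cZ .
\]
In cells with $k\mu|j|>1$ we use $|\bar W|\le C\le Ck^2|j|X$ instead. The pair $(\bar W,\bar Z):=\E(W,Z)$ is bounded and solves the system linearized at $U$, with a forcing of size $O(\E W^2)$. For small $\tau$, the pair $(U,V)+\tau(\bar W,\bar Z)$ is therefore a single pulse with forcing. We apply Proposition \ref{prop:control} to it with a larger $r$, divide by $\tau$, and let $\tau\to0$. The seminorms of $\bar W$ are bounded by weighted integrals over $\cZ$. These are controlled by \eqref{eq:ch2} and by the bounds above, used with $\nu/8$ in place of $\nu$. We obtain
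\begin{equation}\label{eq:mean}
\|\bar W\|_\nu\le k^CX,\qquad\|\bar Z\|_\nu\le\delta k^CX .
\end{equation}

\emph{Step 4: a one-sided bound.} Let $\omega:=e^{\nu(|x|+|t|)}$. Outside $\mathcal E$ we have
\begin{equation}\label{eq:one}
W\le Ck^{-3/4}\omega .
\end{equation}
Indeed, in $\cZ\cap\{|x|\le k\}$ we have $W\le Cg_-\le Ck^{-3/4}$. As $u$ rises monotonically through the levels of the zone, the other points with $W>0$, $|x|\le k$ and $|t|\le\delta^{-1/2}$ are damped. At all remaining points $\omega\ge k$. Finally $|Z|\le C\delta\omega$ by \eqref{eq:edge}. So \eqref{eq:one} follows from \eqref{eq:damp}.

\emph{Step 5: a truncated subsolution.} We work in $\mathcal N:=\{|x|+|t|\le\delta^{-1/2},\ t\le t_0\}$. There $\Psi:=U_t+1/k\ge1/(2k)$. Put
\[
\mathcal L:=\partial_t-\cA-f'(U),\qquad Y:=\max\{W,-2\Psi/k\},\qquad\bar Y:=\E Y .
\]
We have $\mathcal LW=-\kappa Z+O(W^2)$ and $\mathcal L\Psi=-\kappa V_t-f'(U)/k$. Hence $\mathcal L(-2\Psi/k)\le Ck^{-2}\one_\cZ$. In $\cZ$ we have $\Psi\ge c$. Where the truncation is active, $k^2|W|\ge1$. Kato's inequality therefore gives
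\[
\mathcal LY\le CY^2-\kappa Z+Ck^2|Z||W| .
\]
By \eqref{eq:one}, $Y^2\le Ck^{1/2}\omega^2\min\{\|W\|_\nu,1/k\}^2+C\one_{\mathcal E}$. Taking expectations and using \eqref{eq:rare}, \eqref{eq:var} and \eqref{eq:mean}, we find
\begin{equation}\label{eq:sub}
\mathcal L\bar Y\le Ck^{9/10}X\omega^2\qquad\text{in }\mathcal N .
\end{equation}

Next we claim that in $\cZ\cap\mathcal N\cap\{|x|\le k\}$
\begin{equation}\label{eq:Y}
Y\le U_t\max\{-g,-2/k\}+Ck^{7/8}\omega^2\min\{\|W\|_\nu,1/k\}^2+C\one_{\mathcal E}.
\end{equation}
We may work outside $\mathcal E$. If $g>k^{-3/4}$, then $W\le-ck^{-3/4}$, so $Y=-2\Psi/k$ and \eqref{eq:Y} holds. Otherwise $|g|\le C\omega\min\{\|W\|_\nu,k^{-3/4}\}$. In this case the function $Ck^{-3/4}\omega(\xi)-W(\cdot,x)$ is nonnegative on $[t-1,t+1]$ by \eqref{eq:one}. It has bounded second derivative and is $O(k^{-3/4}\omega)$ at $t$. Its first derivative at $t$ is thus $O(k^{-3/8}\omega)$. So $|W_t|\le C\omega\min\{\|W\|_\nu,k^{-3/8}\}$, and \eqref{eq:taylor} proves \eqref{eq:Y}.

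The elementary inequality $\max\{-y,-2\}\le e^{-y}-1-c\varrho(y)$ and \eqref{eq:sign} now give the central estimate
\begin{equation}\label{eq:gain}
\bar Y\le-ck\,\mathcal G+Ck^{9/10}X\omega^2\qquad\text{in }\cZ\cap\mathcal N\cap\{|x|\le k\}.
\end{equation}
Everywhere in $\mathcal N$ we also have $\bar Y\le\bar W+k^2\E W^2\le k^CX\omega^2$. This is at most $X\omega^3$ where $|x|+|t|\ge k$.

\emph{Step 6: Harnack's inequality.} In $\mathcal N\setminus\cZ$ we have $f'(U)\le-c_0$. For small $\nu$, the maximum principle with \eqref{eq:sub} and the last two bounds gives $\bar Y\le Ck^{9/10}X\omega^3$ in $\mathcal N$. Take a fixed cylinder that ends at time $t_0$ and contains $Q$ and $\xi_0$ away from its parabolic boundary. For large $C'$, the function
\[
S:=C'k^{9/10}Xe^{Ct}-\bar Y
\]
is a nonnegative supersolution of $\mathcal L$ there, and $S\ge ck\mathcal G$ on $Q$. Since $W(\xi_0)=0$, we have $\bar Y(\xi_0)=0$. The weak Harnack inequality gives
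\[
ckX\le\int_QS\le CS(\xi_0)\le Ck^{9/10}X .
\]
For large $k$ this forces $X=0$. Then $\mu=0$, and \eqref{eq:var} gives $u=U$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: a rough bound on slopes.} For small $\delta,\eps$, a single pulse with $|q|\le CL$ and $\vs(T(x)-T(0)-q\cdot x)\ge-CL$ satisfies
\begin{equation}\label{eq:rough}
\vs(1-H(q))\le\mu_0 .
\end{equation}
Otherwise a local limit would contradict Lemma \ref{lem:front}(iv), because $H\to\bar H$ locally uniformly.

\emph{Step 2: proof of (i).} Let a pulsating single pulse have slope $q$. Then \eqref{eq:rough} holds with both signs, so $q\neq0$. Take the pulse $U$ with slope $p=q/H(q)$. The point mass at the given pulse is a Gibbs measure with $\mu=|1-H(q)|$ and a suitable $\vs$. By Proposition \ref{prop:rigid}, $H(q)=1$ and the pulse is a time shift of $U$. Limits of pulsating single pulses are pulsating single pulses, so $H$ is continuous.

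\emph{Step 3: the viscosity property.} By Theorem \ref{thm:stim}, a subsequence of $T_n(n\,\cdot)/n$ converges locally uniformly to a Lipschitz function $\cT\ge0$ that vanishes exactly on $K$. Let $\Phi\in C^1$, and let $\vs(\cT-\Phi)$ have a strict local minimum at $x_*\notin K$. Put $q:=\nabla\Phi(x_*)$ and $\mu:=\vs(1-H(q))$. We assume $\mu\ge0$ and have to show that $\mu=0$.

All limits of translates of $u_n$ around $(T_n(j),j)$, with $j/n$ near $x_*$, are single pulses. Translating to lattice points that minimize $\vs(T_n(j)-n\Phi(j/n))$, we obtain one to which Step 1 applies. So $\mu\le\mu_0$ and $q\ne0$. Take $U$ with slope $p=q/H(q)$, and fix $\xi_0=(t_0,x_0)\in\cZ$. Let $\tau_n(j)$ be the first time at which $u_n(\cdot,x_0+j)$ reaches the level $U(\xi_0)$. Then $\tau_n-T_n$ is bounded. For $j/n$ in a small ball around $x_*$, give the translate $u_n(\cdot+\tau_n(j)-t_0,\cdot+j)$ the probability
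\[
\pi_n(j)\ \propto\ \exp\big(-\vs k(\tau_n(j)-n\Phi(j/n))\big).
\]
Since the minimum is strict, the mass outside any smaller ball is exponentially small in $n$. For fixed $i$ and $j/n\to x_*$,
\[
\frac{\pi_n(j+i)}{\pi_n(j)}=(1+o(1))\,e^{-k\mu\,p\cdot i}\,e^{-\vs k(\tau_n(j+i)-\tau_n(j)-p\cdot i)}.
\]
For the translate, $\tau_n(j+i)-\tau_n(j)-p\cdot i$ equals $g(\xi_0+i)-g(\xi_0)$. Shifting the summation index shows that every weak limit of these measures satisfies \eqref{eq:gibbs}. Proposition \ref{prop:rigid} gives $\mu=0$. Thus $\cT$ is a viscosity solution.

\emph{Step 4: conclusion.} The function $\vartheta:=1-e^{-\cT}$ is bounded and Lipschitz, solves $\vartheta+H(\nabla\vartheta)=1$ outside $K$, and vanishes on $K$. For continuous $H$, this Dirichlet problem has at most one bounded Lipschitz viscosity solution \cite{CL}. This proves (ii).

At a point of differentiability, $\cT$ is touched strictly from below by a $C^1$ function, and $H(\nabla\cT)=1$. The measures of Step 3 then converge to the point mass at $U$, which proves (iii).

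For a bounded stimulus we have $K=\{0\}$ in (ii). The convex function $\max_{H(q)\le1}q\cdot x$ is a subsolution, as a supremum of linear subsolutions. Its subgradients at $x\ne0$ lie on the boundary of the convex hull of $\{H\le1\}$, so they satisfy $H\ge1$. Hence this function is $\cT$, and $\mathcal W=\{\cT\le1\}$. By Theorem \ref{thm:stim}, the set $\{u(t,\cdot)>\theta\}$ consists of points of age between $0$ and $C/\delta$, and it contains all points of age between $L$ and $\sigma_1/\delta-L$. This gives (iv).
\end{proof}

\begin{rem}
For constant $A$ and every $a\in(0,\frac12)$, Theorems \ref{thm:exist}, \ref{thm:stim} and \ref{thm:main} need no hypothesis beyond Assumption \ref{as:coeff}. In particular, they apply to the system of \cite{GR} with slow recovery, $\inf\alpha\beta>0$, a constant decay rate, and no inhibitor diffusion. We do not treat the other cases of that system, and we obtain no rate of convergence in Theorem \ref{thm:main}.
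\end{rem}

\appendix
\section{Auxiliary estimates}

\begin{lemma}\label{lem:lin}
Let $c(t,x)\le-c_0$ be bounded, and let $(w,z)$ be a bounded solution of
\[
w_t=\cA w+c\,w-\kappa z+F+G,\qquad z_t=\delta(w-\gamma z).
\]
Assume that it is ancient, in which case $w^0:=0$, or that it starts at $t=0$ from $(w^0,0)$. There are $C,\nu>0$, independent of $\delta$ and $\eps$, such that
\begin{gather}
(|w|+|z|)(t,x)\le C\sup_{t'\le t,\,y}e^{-\nu|x-y|-\nu\delta(t-t')}\big(|F+G|(t',y)+|w^0(y)|\one_{t'=0}\big),\label{eq:R1}\\
|z(t,x)|\le C\sup_ye^{-\nu|x-y|}\Big(\sup_{t'\le t}|F(t',y)|+\delta|w^0(y)|+\delta\int^t|G(t',y)|\,dt'\Big).\label{eq:R2}
\end{gather}
\end{lemma}
\begin{proof}
Let $\omega(y):=e^{-4\nu|y-x'|}$ with arbitrary $x'$, and $E:=\int\omega(\delta w^2+\kappa z^2)$. The coupling terms cancel in $E'$, so for small $\nu$
\[
E'\le-4\nu\delta E+C\delta\int\omega(F+G)^2 .
\]
This proves \eqref{eq:R1} for the local $L^2$-norms of $z$. Now estimate $w$ by Duhamel's formula and the Gaussian bound, in the weighted supremum norm of \eqref{eq:R1}. The contribution of $z$ during the last $\tau$ time units is at most $C\tau\|z\|$. The earlier contribution is bounded by $C(\tau)$ times the local $L^2$-norms. Since $\|z\|\le C\|w\|$ by the second equation, a small $\tau$ gives \eqref{eq:R1}.

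For \eqref{eq:R2}, let $w_1$ solve $\partial_tw_1=\cA w_1+cw_1+G$ with initial value $w^0$, and let $z_1$ solve the second equation with $w_1$. Then $|z_1|\le\delta\int^t|w_1|\,dt'$. By Fubini's theorem and the Gaussian bound, $z_1$ satisfies \eqref{eq:R2}. The pair $(w-w_1,z-z_1)$ solves the system with forcing $F-\kappa z_1$ and zero data, so \eqref{eq:R1} applies to it.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $u_1,u_2$ be bounded ancient solutions of \textup{(N$_0$)} with Lipschitz forcings $F_1\ge0\ge F_2$. Let $(u_1^\tau,u_2^\tau)$, $\tau>\tau_0\ge-\infty$, be defined on $\{t<t_0\}$ by translating one of them in time by $\pm\tau$. Suppose that for all large $\tau$, each point satisfies $u_2^\tau\le2\theta$ or $u_1^\tau\ge1-\theta$. Then one of the following holds.
\begin{enumerate}
\item $u_1^\tau\ge u_2^\tau$ for all $\tau>\tau_0$.
\item For some $\tau>\tau_0$ there are points with $u_2^\tau\in[3\theta,1-3\theta]$ around which $u_1^\tau$ and $u_2^\tau$ have the same limit in the past. The forcings vanish in this limit.
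\end{enumerate}
\end{lemma}
\begin{proof}
Let $w^\tau:=u_1^\tau-u_2^\tau$. For large $\tau$, all points with $w^\tau<0$ are damped, so $w^\tau\ge0$ by \eqref{eq:damp}. Let $\tau_*$ be the infimum of the values beyond which this holds, and suppose that $\tau_*>\tau_0$. If $w^{\tau_*}$ had a positive infimum on $\{3\theta\le u_2^{\tau_*}\le1-3\theta\}$, then all points with $w^\tau<0$ would still be damped for slightly smaller $\tau$. This contradicts the choice of $\tau_*$. So the infimum is zero. Pass to a limit along a minimizing sequence and apply the strong maximum principle.
\end{proof}

\begin{lemma}\label{lem:linger}
Let $u_n$ solve \eqref{eq:sys} or \textup{(N$_0$)}, and converge locally uniformly to an ancient solution $u$ of \textup{(N$_m$)}, where $m=0$ or $m_1\le m\le m_\sharp$. For fixed $M$ and $\vs=\pm1$, suppose that
\[
\vs\big(u(t,x)-u(t-M,x+j)\big)\ge0\qquad\text{for } t\le0,\ |j|\le1,
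\]
with equality for $j=0$ at a point $(0,x_0)$ where $u\ne h_\pm(m)$. Then $u$ is an unstable periodic steady state $q$.

Moreover, the following holds for every large ball $\bb$ and every small $\eta>0$. Let $w_n:=\vs(u_n(t)-u_n(t-M))$. Suppose that $w_n$ and its forcing are at least $-\zeta_n$ on $[-\tau_n,0]\times\bb$ as long as $|u_n-q|\le\eta$ there, where $\zeta_n(1+\tau_n)\to0$. Then $|u_n-q|\le\eta$ on $[-\tau_n,0]\times\bb$ for large $n$.
\end{lemma}
\begin{proof}
By the strong maximum principle, $u$ is $M$-periodic in time. The inequalities for $\pm j$ make it periodic in space. Since (N$_m$) is a gradient flow on the torus, $u$ is a steady state $q$, and $q$ is unstable by Assumption \ref{as:scalar}.

The principal Dirichlet eigenvalue of $\cA+f'(q)$ on large balls tends to the periodic one \cite{BHR}. So it is a number $\lambda>0$ on $\bb$, with eigenfunction $\psi>0$. Put $J_n(t):=\int_\bb w_n\psi$. As long as $|u_n-q|\le\eta$, we have $J_n'\ge\lambda J_n/2-C\zeta_n$. Therefore
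\[
\int_\bb|w_n(t)|\psi\le e^{\lambda t/2}|J_n(0)|+C\zeta_n,\qquad\text{and}\quad J_n(0)\to0 .
\]
Summing over the times $t+M,t+2M,\dots$ gives $\int_\bb|u_n(t)-q|\psi\to0$, uniformly for these $t$. The $u_n$ are uniformly continuous, so $|u_n-q|\le\eta/2$ on $\bb$ for large $n$. Hence the bound $\eta$ is never reached.
\end{proof}

\end{document}
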